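# Invariant subspaces and cyclic vectors of the Dirichlet space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe all closed shift-invariant subspaces of the Dirichlet space and characterize its cyclic vectors. Besides an inner factor and a boundary zero set, only one further kind of condition occurs: square integrability, for hyperbolic area, over a subset of the disc with an explicit self-supporting property. This supplies a correct replacement for the recently disproved Brown–Shields conjecture. As an application, the conjecture is true whenever $\log|f|\in L^p(\mathbb T)$ for some $p>1$.

## 1. Introduction

Let $dA$ and $dm$ be normalized area on $\mathbb D$ and normalized length on $\mathbb T$. The Dirichlet space $\mathcal D$ has norm
$$\|f\|^2=\|f\|_{H^2}^2+D(f),\qquad D(f)=\int_{\mathbb D}|f'|^2dA .$$
An *invariant subspace* is a closed subspace invariant under multiplication by $z$. The smallest one containing $f$ is $[f]$, and $f$ is *cyclic* if $[f]=\mathcal D$. Put
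$$Z(f)=\{\zeta\in\mathbb T:\lim_{r\to1}f(r\zeta)=0\},\qquad \underline Z(f)=\{\zeta\in\mathbb T:\liminf_{z\to\zeta}|f(z)|=0\}.$$

### Previous results

Richter and Sundberg [RS92] proved that every nonzero invariant subspace is $\theta H^2\cap[f]$, with $\theta$ inner and $f$ outer. They also represented $[f]$ as its extremal function times a weighted Dirichlet space. This leaves open which conditions determine $[f]$.

Brown and Shields [BS] proved that a cyclic $f$ is outer and that $Z(f)$ then has logarithmic capacity zero. They conjectured the converse. An outer $f$ is known to be cyclic in the following cases.

* The set $\underline Z(f)$ is countable (Hedenmalm–Shields [HS], Richter–Sundberg [RS94]).
* The $t$-neighbourhoods $E_t$ of $\underline Z(f)$ satisfy $|E_t|=O(t^\mu)$ for some $\mu>0$, and $\int_0 dt/|E_t|=\infty$ (El-Fallah–Kellay–Ransford [EKR]).

See [BEEH] and [CFG] for recent accounts of these and other partial results.

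In November 2026, Chen, Fang and Guo [CFG] disproved the conjecture. Malman [M] then gave smooth counterexamples whose zero set is a Carleson set. Thus inner factors and boundary zeros do not account for all invariant subspaces. To my knowledge, no description of the missing obstruction in general has been given.

### New results

Write
$$t_z=1-|z|^2,\quad \sigma_z(w)=\frac{z-w}{1-\bar zw},\quad k(z,w)=1-|\sigma_z(w)|^2,\quad d\tau(w)=\frac{dA(w)}{t_w^2}.$$
Let $B(z)=\{w:|\sigma_z(w)|<1/2\}$ and $X^+=\bigcup_{z\in X}B(z)$.

Let $W$ be the real Sobolev space on $\mathbb D$, with $\|v\|_W^2=\int(v^2+|\nabla v|^2)\,dA$. For $S\subset\overline{\mathbb D}$ put
$$\operatorname{Cap}S=\inf\{\|v\|_W^2: v\ge1\text{ a.e. on a relative neighbourhood of }S\}.$$
Its null sets are the sets of outer logarithmic capacity zero, and "q.e." means outside such a set.

Fix any $0<\varepsilon\le10^{-5}$. Define the *hull* of $S\subset\overline{\mathbb D}$ and the *potential* of a measurable set $H\subset\mathbb D$ by
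$$\widehat S=\{w\in\mathbb D:\operatorname{Cap}\sigma_w(S)>\varepsilon\},\qquad T_H(z)=\int_Hk(z,w)\,d\tau(w).$$

**Definition.** Let $E\subset\mathbb T$ be Borel, and let $\Omega=\Lambda^+$ for some $\Lambda\subset\mathbb D$, possibly empty. The pair $(E,\Omega)$ is *$K$-admissible* if
$$T_H\ge K\ \text{ on }\Omega,\qquad\text{where } H=\widehat{E\cup\Omega}.$$
We call $\Omega$ $K$-admissible if $(\emptyset,\Omega)$ is. Put
$$\mathcal M(E,\Omega)=\Big\{h\in\mathcal D:\ h=0\text{ q.e. on }E,\ \int_\Omega|h|^2d\tau<\infty\Big\}.$$

Admissibility is a geometric condition, involving no analytic functions. There is a constant $K_0=K_0(\varepsilon)\ge1$ such that the next two theorems hold for each $K\ge K_0$.

**Theorem 1.** *The invariant subspaces of $\mathcal D$ are exactly the spaces*
$$\theta H^2\cap\mathcal M(E,\Omega),$$
*with $\theta$ inner and $(E,\Omega)$ $K$-admissible. If $f\in\mathcal D$ is outer, then $[f]=\mathcal M(Z(f),\Omega)$ for some $K$-admissible pair $(Z(f),\Omega)$.*

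The set $\Omega$ is not unique.

**Theorem 2.** *A function $f\in\mathcal D$ is cyclic if and only if*

1. *$f$ is outer;*
2. *$\operatorname{Cap}Z(f)=0$;*
3. *$\int_\Omega|f|^2d\tau=\infty$ for every nonempty $K$-admissible $\Omega$.*

The third condition can be verified in wide generality.

**Theorem 3.** *An outer function $f\in\mathcal D$ is cyclic in each of the following cases.*

*(a) $\operatorname{Cap}Z(f)=0$ and $\log(1/|f(z)|)\le C(1-|z|)^{-\gamma}$ for some $C$ and some $0<\gamma<1$. The growth condition holds if $\log|f|\in L^p(\mathbb T)$ for some $p>1$.*

*(b) $E=\underline Z(f)$ has capacity zero and $\log\operatorname{dist}(\cdot,E)\in L^p(\mathbb T)$ for some $p>1$.*

Part (b) contains the theorem of [EKR]. It replaces their integral condition by capacity zero and weakens their power condition. Both parts fail for $p=1$, by [CFG] and [M].

### Related constructions and tools

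Kozma and Olevskii [KO] build nested sets by repeatedly dividing arcs very finely and shrinking each piece. They keep a fixed mass on the shrinking sets and exponentiate its Poisson extension. The limit set is negligible on the circle, but its effect in the disc persists.

Admissibility has a parallel in this scheme. Fine division creates a large hull, and $T_H\ge K$ says that enough mass survives the shrinking. Lemma 5 also involves an exponentiation, and Section 6 shows that the Kozma–Olevskii sets give admissible sets. Section 4 proves that admissible sets are the *only* new obstruction.

An estimate of the form "finite implies uniformly bounded", like Proposition 6, appears for particular Cantor sets in [M], following [CFG]. I also use Maz'ya's truncation method, Moser's logarithmic test function, and the entropy function used by Bessonov and Denisov [BD].

## 2. Standard tools

Constants $C,c>0$ depend only on $\varepsilon$. We write $P$ for the Poisson integral of boundary values, $\|\cdot\|_2$ for the $L^2(dA)$ norm, and $W_0$ for the functions in $W$ with zero trace.

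**Sobolev spaces and capacity** ([AH], [FOT], [EKMR]).

* Each $v\in W$ has a quasi-continuous version on $\overline{\mathbb D}$, which we always use. This means that $v$ is continuous off relatively open sets of arbitrarily small capacity. For $h\in\mathcal D$, this version is given by radial limits.
* Inequalities that hold a.e. on a relatively open set hold q.e. there. If $v\ge1$ q.e. on $S$, then $\operatorname{Cap}S\le\|v\|_W^2$. A norm-convergent sequence has a subsequence converging q.e.
* Capacity is countably subadditive. A disc of radius $r\le1/2$ meets $\overline{\mathbb D}$ in a set of capacity at most $C/\log(1/r)$.
* For open $O\subset\mathbb D$, $1/\operatorname{Cap}O$ is comparable to the infimum of $\sup_{x\in\mathbb D}\int\log\frac4{|x-y|}d\lambda(y)$ over probability measures $\lambda$ compactly supported in $O$.
* Hardy's inequality holds:
$$\int v^2d\tau\le\|\nabla v\|_2^2\qquad(v\in W_0).\tag{2.1}$$

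For an automorphism $\psi$, change of variables gives $\operatorname{Cap}\psi(S)\le\|\psi'\|_\infty^2\operatorname{Cap}S$. Hence hulls are open.

**The Dirichlet space.**

**(D1)** (Carleson [C].) The outer factor of a nonzero function in $\mathcal D$ lies in $\mathcal D$. For outer $f$,
$$D(f)=\iint\frac{(|f(\zeta)|^2-|f(\xi)|^2)(\log|f(\zeta)|-\log|f(\xi)|)}{|\zeta-\xi|^2}\,dm\,dm.$$

**(D2)** ([RS92].) Every nonzero invariant subspace is $\theta H^2\cap[f]$, with $\theta$ inner and $f\in\mathcal D$ outer.

**(D3)** ([R], [RS92], [Sh].) Let $f\in\mathcal D$ be outer, and let $\varphi$ be the normalized orthogonal projection of $1$ onto $[f]$. Then $[\varphi]=[f]$, $\varphi$ is a multiplier of $\mathcal D$, and $|\varphi|\le1$. Consequently $\varphi$ is outer, and $\langle\psi\varphi,\varphi\rangle=\psi(0)$ for all $\psi\in\mathcal D$.

**(D4)** ([RS91], [RS92]; see also [EKR, §2].) Let $f_1,f_2\in\mathcal D$. If $|f_1|\le|f_2|$ in $\mathbb D$, then $f_1\in[f_2]$. If both are outer and $f_1f_2\in\mathcal D$, then $[f_1f_2]=[f_1]\cap[f_2]$. For outer $f\in\mathcal D$, the outer functions $f\wedge1$ and $f\vee1$ with boundary moduli $\min(|f|,1)$ and $\max(|f|,1)$ lie in $\mathcal D$, and $[f\wedge1]=[f]$.

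**Kernels.** Let $d$ be the hyperbolic distance, with density $2/t_z$, so that $B(z)$ has radius $\log3$. Put $g(z,w)=\log|\sigma_z(w)|^{-2}$. The objects $k,g,\tau$ and the Dirichlet integral are Möbius invariant. Computing at $z=0$ gives
$$k(z',w)\ge\tfrac13k(z,w)\ \ (z'\in B(z)),\qquad g\ge k,\qquad\int(g-k)(z,w)\,d\tau(w)=1.\tag{2.2}$$
For a smooth superharmonic $v\ge0$, the Riesz decomposition gives
$$v(z)\ge\tfrac14\int g(z,w)(-\Delta v(w))\,dA(w),\tag{2.3}$$
with equality if the circular means of $v$ tend to $0$.

## 3. Admissible pairs give closed subspaces

In this section $\Omega=\Lambda^+$, $S=E\cup\Omega$ and $H=\widehat S$. Put $\mathcal E(h)=D(h)+\int_\Omega|h|^2d\tau$.

**Lemma 4.** *For $h\in\mathcal M(E,\Omega)$,*
$$\int_{H^+\cup\,\Omega}(P|h|)^2d\tau\le C\mathcal E(h).$$

*Proof.* **A counting estimate.** We claim that there is $R=R(\varepsilon)\ge3$ with the following property. Let $\Gamma\subset H$ be finite and $R$-separated for $d$. Let $\chi\in W$ satisfy $0\le\chi\le1$ and vanish q.e. on $S$. If the $\tau$-mean of $\chi$ on $B(z)$ is at least $1/2$ for each $z\in\Gamma$, then
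$$\#\Gamma\le C\|\nabla\chi\|_2^2.\tag{3.1}$$

The hyperbolic Voronoi cells of $\Gamma$ are convex polygons. Their adjacency graph is simple and planar, so at least half of the cells have fewer than 12 sides. Take such a cell $\Pi$, and move its centre to $0$ by an automorphism, moving $S$ and $\chi$ with it. Now $\operatorname{Cap}S>\varepsilon$.

The set $\mathbb D\setminus\Pi$ is covered by at most 11 half-planes at distance at least $R/2$ from $0$. Each has Euclidean diameter at most $Ce^{-R/2}$. Logarithmic cutoffs give a Lipschitz function $0\le\eta\le1$, vanishing off $\Pi$, with $\|1-\eta\|_W^2\le C/R$.

Let $\bar\chi\ge1/2$ be the mean of $\chi$ on $B(0)$. The cell is star-shaped about $0$ and contains $B(0)$. Poincaré's inequality on $B(0)$ and integration along radii therefore give
$$\int_\Pi(\chi-\bar\chi)^2dA\le C\int_\Pi|\nabla\chi|^2dA.$$
The function $v=(1-\eta)+\eta(1-\chi/\bar\chi)$ equals $1$ q.e. on $S$, and $|1-\chi/\bar\chi|\le1$. Hence
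$$\varepsilon<\|v\|_W^2\le C/R+C\int_\Pi|\nabla\chi|^2dA,$$
with absolute constants. Fix $R$ with $C/R<\varepsilon/2$ and sum over these cells. This proves (3.1).

**Truncation.** For $0\le v\in W$, let $M_z(v)$ be a $\tau$-median of $v$ on $B(z)$. Let $\Gamma$ be a maximal $R$-separated subset of a set $X$. The balls of radius $R+3$ about $\Gamma$ cover $X^{++}$ with bounded overlap. Poincaré's inequality on them gives
$$\int_{X^{++}}v^2d\tau\le C\|\nabla v\|_2^2+C\sum_{z\in\Gamma}M_z(v)^2.\tag{3.2}$$

Let $0\le\chi\in W$ vanish q.e. on $S$, and take $X=H$. Applying (3.1) to $\min(1,(2^{-j}\chi-1)_+)$ gives
$$4^j\,\#\{z\in\Gamma:M_z(\chi)\ge2^{j+1}\}\le C\int_{\{2^j<\chi<2^{j+1}\}}|\nabla\chi|^2dA.$$
Summing over $j\in\mathbb Z$ and using (3.2), we obtain
$$\int_{H^+}\chi^2d\tau\le C\|\nabla\chi\|_2^2.\tag{3.3}$$

**Conclusion.** Apply (3.2) with $X=\Lambda$ and $v=|h|$. The discs $B(z)$, $z\in\Gamma$, are disjoint and lie in $\Omega$. Therefore $\int_{\Omega^+}|h|^2d\tau\le C\mathcal E(h)$.

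The function $\chi=|h|\min(1,d(\cdot,\Omega))$ equals $|h|$ off $\Omega^+$, and $\|\nabla\chi\|_2^2\le C\mathcal E(h)$. It vanishes on $\Omega$, and q.e. on $E$ because $\chi\le|h|$. So (3.3) gives $\int_{H^+}|h|^2d\tau\le C\mathcal E(h)$.

Finally, $P|h|-|h|$ lies in $W_0$ and has Dirichlet integral at most $D(h)$. Apply (2.1) to it. ∎

**Lemma 5.** *For $h\in\mathcal D$ and $z\in\mathbb D$ with $h(z)\neq0$,*
$$|h(z)|\,e^{T_H(z)/4}\le P|h|(z)+C\int_{H^+}k(z,w)^{3/4}\,P|h|(w)\,d\tau(w).$$

*Proof.* By Möbius invariance, assume $z=0$. Put
$$N(\zeta)=\int_0^1 \mathbf 1_H(r\zeta)\frac{2r\,dr}{1-r^2},\qquad\text{so that}\qquad\int N\,dm=T_H(0).$$
Subharmonicity of $\log|h|$ and Jensen's inequality give
$$|h(0)|e^{T_H(0)/4}\le\int|h|e^{N/4}dm.$$
(If $N\notin L^1$, truncate it first.) The integral defining $N$, stopped at $r$, is at most $-\log(1-r^2)$. Differentiating its exponential gives
$$e^{N(\zeta)/4}\le1+\tfrac14\int_0^1\mathbf 1_H(r\zeta)(1-r^2)^{-5/4}\,2r\,dr.$$
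If $r\zeta\in H$, then $r\xi\in H^+$ on the arc $|\xi-\zeta|<(1-r)/2$. This arc has harmonic measure at least $c$ from $r\zeta$. By symmetry of the Poisson kernel,
$$\int|h(\zeta)|\mathbf 1_H(r\zeta)\,dm(\zeta)\le C\int P|h|(r\xi)\,\mathbf 1_{H^+}(r\xi)\,dm(\xi).$$
Combining the three inequalities proves the lemma. ∎

**Proposition 6.** *There is $K_0\ge 1$ such that, if $(E,\Omega)$ is $K$-admissible with $K\ge K_0$, then*
$$\int_\Omega|h|^2d\tau\le D(h)\qquad\text{for all }h\in\mathcal M(E,\Omega).\tag{3.4}$$
*In particular, $\mathcal M(E,\Omega)$ is an invariant subspace.*

*Proof.* The standard Forelli–Rudin estimate gives
$$\int k(z,w)^{3/4}t_w^{1/2}d\tau(w)=t_z^{3/4}\int\frac{t_w^{-3/4}\,dA(w)}{|1-\bar zw|^{3/2}}\le Ct_z^{1/2}.$$
By Schur's test, the kernel $k^{3/4}$ defines a bounded operator on $L^2(\tau)$. Take $L^2(\Omega,\tau)$ norms in Lemma 5 and use Lemma 4:
$$e^{K/2}\int_\Omega|h|^2d\tau\le C_1\Big(D(h)+\int_\Omega|h|^2d\tau\Big).$$
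The integral is finite, so (3.4) follows once $e^{K_0/2}\ge2C_1$.

By Fatou's lemma, (3.4) passes to limits in $\mathcal D$. So does vanishing q.e. on $E$. Thus $\mathcal M(E,\Omega)$ is closed, and it is clearly invariant. ∎

## 4. Every invariant subspace arises in this way

Let $f\in\mathcal D$ be outer, and let $\varphi$ be as in (D3). Since $[\varphi]=[f]$, the sets $Z(f)$ and $E:=Z(\varphi)$ differ by a set of capacity zero. Such a difference affects neither $\mathcal M$ nor admissibility. Put
$$V=|\varphi|^2,\quad U=PV,\quad a=\log U,\quad b=\log V,\quad u=a-b.$$
Then $0<V\le U\le1$ in $\mathbb D$, and $U,V\in W$ have the same trace. Set
$$L=8K,\qquad\Omega=\{u>L\}^+,\qquad H=\widehat{E\cup\Omega}.$$
We shall prove that $(E,\Omega)$ is $K$-admissible and that $[\varphi]=\mathcal M(E,\Omega)$.

We have $u\ge0$ and $-\Delta u=|\nabla a|^2$. Harnack's inequality gives $|\nabla a(z)|\le2/t_z$. The circular means of $b$ equal $\int\log|\varphi|^2dm$, because $\varphi$ is outer. By Fatou's lemma, the upper limit of the circular means of $a$ is at most this number. Hence the means of $u$ tend to $0$, and (2.3) gives
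$$u(z)=\int g(z,w)\,\omega(w)\,d\tau(w),\qquad0\le\omega\le1.\tag{4.1}$$
By (2.2),
$$u\ge\tfrac13(u(z)-1)\quad\text{on }B(z).\tag{4.2}$$

The next lemma is where extremality of $\varphi$ is used.

**Lemma 7.** *Let $0\le\chi\in W$ vanish a.e. on $\{u>L\}$ and q.e. on $E$. Then*
$$\|\chi\nabla b\|_2\le4L\|\nabla\chi\|_2,\qquad\|\chi u\|_{L^2(\tau)}\le7L\|\nabla\chi\|_2.$$

*Proof.* For bounded $v\in W$ define
$$I(v)=\int(\nabla v\cdot\nabla V+v\Delta V)\,dA,\qquad J(v)=\int\nabla v\cdot\nabla U\,dA.$$
Here $\Delta V=4|\varphi'|^2$ is integrable. Both functionals vanish on test functions. By bounded approximation they vanish on bounded elements of $W_0$, so they depend only on the trace of $v$.

If $v$ is harmonic, then $v=\operatorname{Re}\psi$ for some $\psi\in\mathcal D$, and $J(v)=\int\nabla v\cdot\nabla V\,dA$. Also
$$\operatorname{Re}\big((\psi\varphi)'\overline{\varphi'}\big)=v|\varphi'|^2+\tfrac12\nabla v\cdot\nabla V.$$
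Taking real parts in $\langle\psi\varphi,\varphi\rangle=\psi(0)$ yields
$$I(v)+J(v)=4\int_{\mathbb T}v\,(1-|\varphi|^2)\,dm.\tag{4.3}$$
This identity therefore holds for every bounded $v\in W$.

Suppose first that $\chi$ is bounded and vanishes a.e. on $\{V<\delta\}$ for some $\delta>0$. In products with $\chi$ we may replace $U,V$ by $\max(U,\delta),\max(V,\delta)$. It follows that $\chi^2/V$ and $\chi^2/U$ are bounded elements of $W$ with the same nonnegative trace. Likewise, $\chi u$ and $\chi^2u/V$ are bounded elements of $W_0$. The numbers
$$X=\|\chi\nabla a\|_2,\qquad Y=\|\chi\nabla b\|_2,\qquad \Xi=\|\nabla\chi\|_2$$
are finite.

Since $\Delta V=V|\nabla b|^2$, identity (4.3) gives
$$0\le I(\chi^2/V)+J(\chi^2/U)=\int\nabla(\chi^2)\cdot(\nabla b+\nabla a)\,dA-X^2.$$
Thus $X^2\le2\Xi(X+Y)$. Next,
$$0=I(\chi^2u/V)=\int\big(\chi^2(\nabla a-\nabla b)+2\chi u\nabla\chi\big)\cdot\nabla b\,dA.$$
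Since $u\le L$ where $\chi\ne0$, this gives $Y\le X+2L\Xi$.

Therefore $X^2\le4\Xi X+4L\Xi^2$. As $L\ge8$, we get $X\le2L\Xi$ and $Y\le4L\Xi$. By (2.1),
$$\|\chi u\|_{L^2(\tau)}\le\|\nabla(\chi u)\|_2\le X+Y+L\Xi\le7L\Xi.$$

For general $\chi$, put $\chi_s=\min((\chi-s)_+,1/s)$ with $s>0$. Choose relatively open sets $O_n$ with $\operatorname{Cap}O_n\to0$ such that, off $O_n$, both $\chi$ and $\varphi$ are continuous and $\varphi=0$ implies $\chi=0$. Then $V$ has a positive lower bound on the compact set $\{\chi\ge s\}\setminus O_n$.

Choose $0\le v_n\le1$ with $v_n=1$ a.e. on $O_n$ and $\|v_n\|_W\to0$. The case already proved applies to $\chi_s(1-v_n)$, whose gradient has norm at most $\|\nabla\chi\|_2+\|v_n\|_W/s$. Let $n\to\infty$ and then $s\to0$, using Fatou's lemma. ∎

### Proof of Theorem 1

**Step 1: $\{u>L/2\}\subset H$.** Suppose $u(w)>L/2$. By (4.2), $u\ge L/8$ on $B(w)$. Let $0\le v\le1$ be a competitor in the definition of $\operatorname{Cap}\sigma_w(E\cup\Omega)$. Lemma 7, applied to $\chi=1-v\circ\sigma_w$, gives
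$$\frac L8\Big(\frac12-\|v\|_W\Big)\le\frac L8\|1-v\|_{L^2(B(0),dA)}\le7L\|v\|_W.$$
Hence $\|v\|_W^2\ge114^{-2}>\varepsilon$, and $w\in H$.

**Step 2: admissibility.** Split the potential (4.1) as $u_1+u_2$, integrating over $\{u>L/2\}$ and $\{u\le L/2\}$ respectively. By Step 1 and (2.2), $u_1\le T_H+1$.

On the support of its measure, $u_2\le u\le L/2$. The maximum principle for Green potentials gives $u_2\le L/2$ everywhere. Thus $T_H\ge L/2-1$ on $\{u>L\}$. By (2.2), $T_H\ge L/8=K$ on $\Omega$.

**Step 3: $[\varphi]\subset\mathcal M(E,\Omega)$.** For $\delta>0$, Douglas's formula for the Dirichlet form and (D1) give
$$\int\frac{|\nabla U|^2}{U+\delta}\,dA
=2\iint\frac{V(\zeta)-V(\xi)}{|\zeta-\xi|^2}\log\frac{V(\zeta)+\delta}{V(\xi)+\delta}\,dm\,dm\le4D(\varphi).$$
Letting $\delta\to0$, we see that $\sqrt U\in W$, with trace $|\varphi|$. By (2.1), $\sqrt U-|\varphi|\in L^2(\tau)$.

On $\Omega$ we have $u\ge2$ by (4.2), so $|\varphi|\le\sqrt U-|\varphi|$ there. Hence $\varphi\in\mathcal M(E,\Omega)$, and Proposition 6 gives the inclusion.

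**Step 4: $\mathcal M(E,\Omega)\subset[\varphi]$.** Let $0\ne h\in\mathcal M(E,\Omega)$, and put
$$\chi=|h|\min\big(1,d(\cdot,\{u>L\})\big).$$
Then $\chi=|h|$ off $\Omega$, and $\chi\in W$ because $\int_\Omega|h|^2d\tau<\infty$. Lemma 7 applies and gives
$$\int_{\mathbb D\setminus\Omega}|h|^2|\varphi'/\varphi|^2dA<\infty.$$
Using $|\varphi|\le1$ and the Schwarz–Pick lemma,
$$|(\varphi^{1/n})'(z)|\le\min\big(|\varphi'(z)/\varphi(z)|,\ 1/t_z\big).$$
Use the first bound off $\Omega$ and the second on $\Omega$. The functions $h_n=h\varphi^{1/n}$ are then bounded in $\mathcal D$. They converge to $h$ pointwise, hence weakly. It remains to show that $h_n\in[\varphi]$.

Let $h_o$ be the outer factor of $h$. By (D1), both $h_o$ and $h_o\varphi^{1/n}$ lie in $\mathcal D$. We now apply (D4). The bounded function $p=1/(h_o\vee1)$ lies in $\mathcal D$. It is cyclic, since $[p]\cap[h_o\vee1]=[1]$. The bounded outer function
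$$q=p\cdot\big((h_o\varphi^{1/n})\wedge1\big)\in\mathcal D$$
satisfies $|q|^n\le|\varphi|$ on $\mathbb T$, and hence in $\mathbb D$. Therefore
$$h_n\in[h_o\varphi^{1/n}]=[q]=[q^n]\subset[\varphi].$$

We have proved that $[f]=\mathcal M(Z(f),\Omega)$. Together with (D2) and Proposition 6, this proves Theorem 1. The zero subspace is $\mathcal M(\mathbb T,\emptyset)$. ∎

### Proof of Theorem 2

Conditions 1 and 2 are necessary by [BS]. If condition 3 fails for some $\Omega$, then $[f]\subset\mathcal M(\emptyset,\Omega)$. This space omits $1$, since otherwise (3.4) would give $\tau(\Omega)=0$.

Conversely, conditions 1 and 2 and Theorem 1 give $[f]=\mathcal M(\emptyset,\Omega)$ for a $K$-admissible $\Omega$. Condition 3 forces $\Omega=\emptyset$, so $[f]=\mathcal D$. ∎

## 5. Proof of Theorem 3

If $\log|f|\in L^p$, Hölder's inequality gives the growth condition with $\gamma=1/p$.

Part (b) follows from (a). Indeed, we may assume $E\neq\emptyset$. The outer function with boundary modulus $\operatorname{dist}(\cdot,E)$ lies in $\mathcal D$ and in $[f]$, by [EKR, Corollary 4.2 and Theorem 3.1]. Its radial zeros lie in $E$, so it is cyclic by (a).

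Suppose now that $f$ satisfies (a) but is not cyclic. Take $K$ large, depending only on $\varepsilon$. Theorem 2 gives a nonempty $K$-admissible $\Omega$ with $f\in\mathcal M(\emptyset,\Omega)$. Put $H=\widehat\Omega$ and $T=T_H$. We shall construct measures with uniformly bounded logarithmic potentials on sets where $f$ is arbitrarily small.

Constants $C_*$ may depend on $f,\gamma,K,\Omega$. Constants $C,c$ still depend only on $\varepsilon$. Since $\int k^{3/2}d\tau=2$, Lemmas 4 and 5 and Cauchy–Schwarz give $|f|e^{T/4}\le P|f|+C_*$. Hence
$$T(z)\le C_*t_z^{-\gamma}.\tag{5.1}$$

Put $\rho(z,w)=|1-\bar zw|$. It satisfies the triangle inequality, and
$$\max(|z-w|,\,t_z/2)\le\rho(z,w)\le|z-w|+t_z.$$
Write
$$Q(z,r)=\{w\in\mathbb D:\rho(z,w)<rt_z\},\quad\ell(z)=\log\frac4{t_z},\quad\Phi_\mu(x)=\int\log\frac4{\rho(x,y)}\,d\mu(y).$$
We use the following observation twice. If $t_z\le2s<1$ and $z'$ is the point on the radius through $z$ with $t_{z'}=2s$, then
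$$\rho(z,z')\le t_{z'},\qquad\{\rho(z,\cdot)<s\}\subset Q(z',2).\tag{5.2}$$

**Step 1: discarding points whose potential comes from far away.** Let
$$F=\{w\in H:\ T(w)\le1+4T_{H\cap Q(w,2)}(w)\}.$$
We claim that
$$T_{H\setminus F}\le256\sqrt T.\tag{5.3}$$
The function $T$ is positive, smooth and superharmonic. Differentiating $T\circ\sigma_w$ at $0$ gives
$$t_w|\nabla T(w)|=2\Big|\int_H\sigma_w(x)\,k(w,x)\,d\tau(x)\Big|.$$
Since $\bar w\sigma_w(x)=1-t_w/(1-\bar wx)$, its real part is at least $1/2$ off $Q(w,2)$. It is at least $-1$ everywhere. For $w\in H\setminus F$ we thus have $T(w)>1$ and $t_w|\nabla T(w)|\ge T(w)/4$. At such points,
$$-\Delta\sqrt T\ge\tfrac14T^{-3/2}|\nabla T|^2\ge\frac1{64\,t_w^2}.$$
Applying (2.3) to the superharmonic function $\sqrt T$ proves (5.3).

Define the finite measure $d\nu=\mathbf 1_F\,t_w\,d\tau(w)$, so that $T_F(z)=t_z\int\rho(z,w)^{-2}d\nu(w)$. We have $\nu(Q(z,2))\le4t_zT(z)$. Therefore (5.1) and (5.2) give
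$$\nu\{\rho(x,\cdot)<s\}\le C_*s^{1-\gamma}\qquad(x\in\mathbb D,\ s>0).\tag{5.4}$$

Choose $R_0\ge4$ so that discs of radius $2/R_0$ have capacity less than $\varepsilon/2$. In this section put
$$R=7R_0,\qquad c_1=\frac1{32R_0},\qquad G=\{z\in\mathbb D:\nu(Q(z,2))\ge c_1Kt_z/32\}.$$

**Step 2: from $F$ to $G$.** *For each $w\in F$ with $t_w<1/(7R)$, there is a finitely supported probability measure $\lambda_w$ on $G\cap Q(w,R)$ with $\Phi_{\lambda_w}\le C\ell(w)$.*

Suppose first that $T(w)\ge c_1K$. For large $K$, the definition of $F$ and (5.3) give
$$\frac{4\nu(Q(w,2))}{t_w}\ge T_{F\cap Q(w,2)}(w)\ge\frac{T(w)-1}4-256\sqrt{T(w)}\ge\frac{T(w)}8.$$
So $w\in G$, and we take the point mass at $w$.

Now suppose $T(w)<c_1K$. The map $\sigma_w$ sends $\mathbb D\setminus Q(w,R_0)$ into a disc of radius $2/R_0$. Hence $\sigma_w(\Omega\cap Q(w,R_0))$ has capacity greater than $\varepsilon/2$. It therefore carries a compactly supported probability measure with logarithmic potential at most $C$. Pull this back to a measure $\lambda$ on $\Omega\cap Q(w,R_0)$. Since $|\sigma_w(x)-\sigma_w(y)|\le4\rho(x,y)/t_w$, we get $\Phi_\lambda\le\ell(w)+C$.

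Let $z\in\Omega\cap Q(w,R_0)$. By admissibility and (5.3), $T_F(z)\ge K/2$. For $x\notin Q(w,2R_0)$ we have $k(z,x)\le8R_0k(w,x)$, so these $x$ contribute at most $K/4$ to $T_F(z)$. Thus
$$t_z\int_{\{\rho(z,x)<3R_0t_w\}}\rho(z,x)^{-2}d\nu(x)\ge K/4.$$
It follows that $\nu\{\rho(z,\cdot)<s\}>Ks/20$ for some $s\in(t_z/2,3R_0t_w]$. Otherwise the left side would be at most $t_z\int_{t_z/2}^\infty2s^{-3}(Ks/20)\,ds=K/5$.

The corresponding point $z'$ of (5.2) lies in $G\cap Q(w,R)$, and $z\in Q(z',2)$. Finitely many of these open sets $Q(z',2)$ cover the support of $\lambda$. Partition the support accordingly, and move the mass of each part to its point $z'$. Since $\rho(x,z)\le5\rho(x,z')$ for $z\in Q(z',2)$, the potential increases by at most $\log5$. This gives $\lambda_w$.

After doubling $C$, each $\lambda_w$ also serves for all nearby points. So we may choose $w\mapsto\lambda_w$ Borel and countably valued.

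Moreover, $G\ne\emptyset$. Indeed, $T_F\ge K/2$ on $\Omega$, whereas $\tau\{t_w\ge1/(7R)\}\le7R$. So $F$ contains a point to which this step applies.

**Step 3: from $G$ to $F$.** Let $z\in G$. The part of $Q(z,2)$ where $t_w\ge t_z/(7R)$ has $\nu$-measure at most $28Rt_z$. For large $K$, the remaining part has measure at least $cKt_z$. Let $\nu_z$ be the normalized restriction of $\nu$ to this remaining part.

With $s_0=t_z^{1/(1-\gamma)}$, estimate (5.4) gives
$$\Phi_{\nu_z}\le\log\frac4{s_0}+\frac{C_*}{t_z}\int_0^{s_0}s^{-\gamma}ds\le A_0\ell(z),\tag{5.5}$$
where $A_0$ is a constant of type $C_*$.

For fixed $x$, the set $\{w:\rho(x,w)<14Rt_w\}$ has $\tau$-measure at most $C$ in each dyadic range of $t_w$. Consequently,
$$\int_{\{\rho(x,w)<14Rt_w\}}\ell(w)\,d\nu_z(w)\le\frac CK\sum_{j\ge0}2^{-j}(\ell(z)+j)\le\frac CK\ell(z).\tag{5.6}$$

**Step 4: iteration.** Fix $\delta>0$ and put $A=2A_0+2$, which does not depend on $\delta$. For each $z\in G$ we construct a probability measure $\mu_z$, Borel in $z$, such that
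$$\mu_z\text{ is carried by }H\cap\{t_w<\delta\}\cap Q(z,3),\qquad\Phi_{\mu_z}\le A\ell(z).\tag{5.7}$$

If $t_z\le\delta$, take $\mu_z=\nu_z$. Suppose the measures are constructed for $t_z\le3^n\delta$. For $3^n\delta<t_z\le3^{n+1}\delta$ put
$$\tilde\mu_w=\int\mu_y\,d\lambda_w(y),\qquad\mu_z=\int\tilde\mu_w\,d\nu_z(w).$$
The points involved satisfy $t_y<2Rt_w<t_z/3$, so $\mu_y$ is already defined. Also $Q(y,3)\subset Q(w,7R)\subset Q(z,3)$, which gives the first half of (5.7).

For any probability measure $\mu$ on $Q(y,r)$, the triangle inequality gives
$$\Phi_\mu(x)\le\log\frac8{\rho(x,y)}\qquad\text{if }\rho(x,y)\ge2rt_y.\tag{5.8}$$
With the induction hypothesis, this implies $\Phi_{\mu_y}(x)\le CA\log(4/\rho(x,y))$ for every $x$. Step 2 then gives $\Phi_{\tilde\mu_w}\le CA\ell(w)$.

Use this last bound when $\rho(x,w)<14Rt_w$, and use (5.8) for $\tilde\mu_w$ otherwise. By (5.5) and (5.6),
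$$\Phi_{\mu_z}\le\log2+A_0\ell(z)+\frac{CA}K\ell(z)\le A\ell(z),$$
provided $K\ge2C$. This proves (5.7).

**Step 5: the contradiction.** Fix $z\in G$. Spread the mass of $\mu_z$ at each point $w$ uniformly over the disc $\Delta_w=\{y:|y-w|<t_w/10\}$. The resulting probability measure has logarithmic potential at most $A\ell(z)+C$, independently of $\delta$.

By Lemma 4, $f\in L^2(H^+,\tau)$. Hence
$$\sup_{\Delta_w}|f|^2\le C\int_{B(w)}|f|^2d\tau\longrightarrow0\qquad(w\in H,\ t_w\to0).$$
Given $\eta>0$, our measure is therefore carried by $\{y\in\mathbb D:|f(y)|<\eta\}$ when $\delta$ is small. The capacity of this set is thus bounded below independently of $\eta$.

On the other hand, $\operatorname{Cap}Z(f)=0$. So $f$ is continuous and zero-free on the complement in $\overline{\mathbb D}$ of an open set of arbitrarily small capacity. By compactness, $\operatorname{Cap}\{|f|<\eta\}\to0$ as $\eta\to0$. This contradiction proves Theorem 3. ∎

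## 6. The Kozma–Olevskii sets give admissible sets

We finish with an example illustrating the definition. It recovers smooth counterexamples like those of [M].

Fix $M\ge1$, and let $E_0=\mathbb T$ and $r_1=1/4$. At stage $n$, divide $E_{n-1}$ into $N_n$ arcs of normalized length $r_n$. Replace each by the concentric closed arc of length $\delta_n\le r_n/2$, and call the union $E_n$. Choose $\delta_n$ so small that $\operatorname{Cap}E_n<1/n$. Then set
$$r_{n+1}=\delta_n\big/\big\lceil e^{Mr_n/\delta_n}\big\rceil,\qquad\text{so that}\qquad M\le\frac{\delta_n}{r_n}\log\frac{\delta_n}{r_{n+1}}\le2M.$$
Let $\Lambda=\bigcup_{n\ge1}(1-r_n)E_{n-1}$ and $\Omega=\Lambda^+$.

Suppose $w=(1-s)\zeta$, with $\zeta\in E_n$ and $r_{n+1}\le s\le\delta_n$. Then $\sigma_w(\Lambda)$ contains an arc whose diameter, and hence capacity, exceeds an absolute constant. If $\varepsilon$ is chosen below this constant, then $w\in\widehat\Omega$. Integrating over these $w$ gives
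$$T_{\widehat\Omega}(z)\ge c\,\frac{\delta_n}{r_n}\log\frac{\delta_n}{r_{n+1}}\ge cM\qquad(z\in(1-r_n)E_{n-1}).$$
By (2.2), $\Omega$ is $K_0$-admissible for large $M$.

The set $E=\bigcap E_n$ has capacity zero. Put $l_n=m(E_n)\le2^{-n}$ and $x_n=l_n\log(1/r_{n+1})$. Since $l_n=l_{n-1}\delta_n/r_n$,
$$x_n\le\tfrac12x_{n-1}+(2M+1)l_{n-1},$$
so $\sum x_n<\infty$. The integral of $\log^+(1/\operatorname{dist}(\cdot,E))$ over $E_n\setminus E_{n+1}$ is at most $Cx_n$. Thus $E$ is a Carleson set.

By [TW], there is an outer function $f$, smooth on $\overline{\mathbb D}$, whose zero set is exactly $E$. It satisfies
$$\int_\Omega|f|^2d\tau\le C_f\sum_nN_nr_n^2<\infty.$$
So $f$ meets the first two conditions of Theorem 2 and fails the third.

## References

[AH] D. R. Adams, L. I. Hedberg, *Function Spaces and Potential Theory*, Springer, 1996.

[BD] R. Bessonov, S. Denisov, Zero sets, entropy, and pointwise asymptotics of orthogonal polynomials, *J. Funct. Anal.* 280 (2021).

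[BEEH] H. Bahajji-El Idrissi, O. El-Fallah, Y. Elmadani, A. Hanine, Superharmonically weighted Dirichlet spaces, arXiv:2605.13787.

[BS] L. Brown, A. L. Shields, Cyclic vectors in the Dirichlet space, *Trans. Amer. Math. Soc.* 285 (1984).

[C] L. Carleson, A representation formula for the Dirichlet integral, *Math. Z.* 73 (1960).

[CFG] B. Chen, X. Fang, F. Guo, The Brown–Shields conjecture: two approximation theorems and a counterexample, arXiv:2611.16997.

[EKMR] O. El-Fallah, K. Kellay, J. Mashreghi, T. Ransford, *A Primer on the Dirichlet Space*, Cambridge University Press, 2014.

[EKR] O. El-Fallah, K. Kellay, T. Ransford, On the Brown–Shields conjecture for cyclicity in the Dirichlet space, *Adv. Math.* 222 (2009); arXiv:0809.4557.

[FOT] M. Fukushima, Y. Oshima, M. Takeda, *Dirichlet Forms and Symmetric Markov Processes*, 2nd ed., de Gruyter, 2011.

[HS] H. Hedenmalm, A. Shields, Invariant subspaces in Banach spaces of analytic functions, *Michigan Math. J.* 37 (1990).

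[KO] G. Kozma, A. Olevskii, A null series with small anti-analytic part, *C. R. Math. Acad. Sci. Paris* 336 (2003).

[M] B. Malman, Polar Carleson zero set preventing Dirichlet cyclicity, arXiv:2611.32235.

[R] S. Richter, Invariant subspaces of the Dirichlet shift, *J. Reine Angew. Math.* 386 (1988).

[RS91] S. Richter, C. Sundberg, A formula for the local Dirichlet integral, *Michigan Math. J.* 38 (1991).

[RS92] S. Richter, C. Sundberg, Multipliers and invariant subspaces in the Dirichlet space, *J. Operator Theory* 28 (1992).

[RS94] S. Richter, C. Sundberg, Invariant subspaces of the Dirichlet shift and pseudocontinuations, *Trans. Amer. Math. Soc.* 341 (1994).

[Sh] S. Shimorin, Reproducing kernels and extremal functions in Dirichlet-type spaces, *Zap. Nauchn. Sem. POMI* 255 (1998).

[TW] B. A. Taylor, D. L. Williams, Ideals in rings of analytic functions with smooth boundary values, *Canad. J. Math.* 22 (1970).
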